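\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\RR}{{\mathbb R}}
\newcommand{\FF}{\mathcal F}
\newcommand{\DD}{\mathcal D}
\newcommand{\Fl}{\mathcal R}
\newcommand{\Fol}{\operatorname{Fol}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Homeo}{\operatorname{Homeo}}
\newcommand{\Int}{\operatorname{Int}}
\newcommand{\id}{\operatorname{id}}

\theoremstyle{definition}
\newtheorem{df}{Definition}[section]
\theoremstyle{plain}
\newtheorem{thm}[df]{Theorem}
\newtheorem{cor}[df]{Corollary}
\newtheorem{lem}[df]{Lemma}
\newtheorem{prop}[df]{Proposition}


\begin{document}

\title[Finiteness and regularity for taut foliations]{Twisting along trees of curves, and finiteness and regularity for taut foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A hyperbolic rational homology 3-sphere has only finitely many co-oriented taut $C^0$ foliations, up to deformation through taut foliations. On any closed oriented hyperbolic 3-manifold, the same holds for the foliations whose Euler class satisfies Thurston's inequality strictly.

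Every co-oriented taut $C^0$ foliation of a rational homology 3-sphere can be deformed, by an arbitrarily small amount, to a taut foliation of class $C^{1+\alpha}$ for some $\alpha>0$.

Both results come from a local statement. Near a foliation with no invariant transverse measure, approximately flat holonomy can be corrected to flat holonomy, continuously in the data. The correction is a product of Goldman-type twists along curves embedded in the leaves. These curves form finitely many infinite trees, and the twisting time is shared among the branches.
\end{abstract}

\maketitle

\section{Introduction}

Several finiteness theorems constrain the taut foliations of a closed 3-manifold $M$. Kronheimer and Mrowka \cite{KM} showed that their plane fields lie in finitely many homotopy classes. For atoroidal $M$, Gabai \cite{Ga2} showed that they are carried by finitely many branched surfaces, and Colin, Giroux and Honda \cite{CGH} showed that only finitely many tight contact structures, up to isotopy, are available to approximate them.

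These theorems do not say when one foliation can be deformed into another. If Reeb components are allowed, smooth foliations with homotopic plane fields lie in the same connected component, by work of Eynard-Bontemps \cite{Ey}. Vogel \cite{Vo} and Bowden \cite{Bo1} found that the plane field does not determine the deformation class of a taut foliation. Mann \cite{Ma} showed that even $C^0$ foliations transverse to one flow can lie in different components. As far as we know, it has remained open whether the number of deformation classes is finite. We prove that it is finite for hyperbolic rational homology spheres.

Our foliations are co-oriented, of codimension one, and of class $C^0$. For a smooth nonsingular flow $\Phi$, let $\Fol(\Phi)$ be the space of foliations transverse to $\Phi$, with the topology of uniform convergence of plaques (see Section \ref{background}). {\em Deformation equivalence} is the relation generated by isotopies and by paths of taut foliations in the spaces $\Fol(\Phi)$. A foliation is {\em hypertaut} if it has no nonzero invariant transverse measure. On a rational homology sphere, taut and hypertaut mean the same thing.

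\medskip

Our two main results, Theorems B and C, both use the following local theorem, which requires no hypothesis on $M$.

\medskip

\noindent{\bf Theorem A. }{\em The space $\Fol(\Phi)$ is locally contractible at every hypertaut foliation.}

\medskip

Thurston \cite{Th2} proved that the Euler class of a taut foliation satisfies $|\langle e(\FF),[S]\rangle|\le|\chi(S)|$ for every embedded closed connected oriented surface $S$ of genus at least two. Call $e(\FF)$ {\em non-extremal} if this inequality is always strict. Every torsion class is non-extremal.

\medskip

\noindent{\bf Theorem B. }{\em On a closed oriented hyperbolic 3-manifold, the taut foliations with non-extremal Euler class fall into finitely many deformation classes. In particular, a hyperbolic rational homology sphere has finitely many taut foliations up to deformation.}

\medskip

The second main result concerns regularity. Many constructions of taut foliations give only $C^0$ foliations. Calegari \cite{Ca} showed that the leaves can be made smooth, and Bowden \cite{Bo2} and Kazez and Roberts \cite{KR} extended contact approximation to this setting. The transverse structure is harder to improve: Brittenham, Naimi and Roberts \cite{BNR} found graph manifolds on which foliations without compact leaves exist in class $C^0$ but not in class $C^2$. For hypertaut foliations we show that one derivative can always be gained.

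\medskip

\noindent{\bf Theorem C. }{\em Every hypertaut $\FF\in\Fol(\Phi)$ is a limit of hypertaut foliations $\FF_k$, deformation equivalent to $\FF$, such that an arbitrarily small isotopy carries $\FF_k$ to a foliation of class $C^{1+\alpha_k}$, with $\alpha_k>0$.

Consequently, if $M$ is hyperbolic or is a rational homology sphere, and $M$ has a taut $C^0$ foliation, then $M$ has a taut foliation of class $C^{1+\alpha}$ for some $\alpha>0$.}

\medskip

For a circle bundle over a closed oriented surface $\Sigma$, Theorems A and C become statements about the representation spaces studied in \cite{Ma,MW}.

\medskip

\noindent{\bf Corollary D. }{\em Suppose that $\rho\in\Hom(\pi_1\Sigma,\Homeo_+(S^1))$ preserves no probability measure, as is the case when its Euler number is nonzero. Then $\Hom(\pi_1\Sigma,\Homeo_+(S^1))$ is locally contractible at $\rho$, and $\rho$ is a limit of actions by $C^1$ diffeomorphisms.}

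\medskip

Here is the plan of the proofs. We cut $M$ into flow boxes and record a foliation by its holonomy along their vertical walls. The possible records form a convex set $\DD$. Those that come from foliations form a subset $\Fl$, defined by one flatness relation for each box. Interpolating between two points of $\Fl$, or smoothing one of them, violates the relations slightly. The problem is to repair them.

The method resembles that of Herald and Kirk \cite{HK}, who perturb flat $SU(2)$ connections along an embedded curve by means of a freely chosen function. They compute the effect on the holonomy of loops crossing the curve and recognize it as one of Goldman's twist flows \cite{Go}. They then show that finitely many such twists, applied in succession, move the equations of interest in every direction. Our twists use homeomorphisms of an interval in place of $SU(2)$. A twist flow along a closed curve preserves flatness, and so cannot restore it. We twist instead along curves with one end at infinity, which alters exactly one relation.

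A single ray does not suffice, because the resulting twist need not depend continuously on the data, and need not be differentiable. We therefore use a branching tree of rays and divide the twisting time at each fork. Favoring the thinner branch gives continuity, and dividing equally gives differentiability. The first choice yields the following statement, which is Theorem \ref{retract} below.

\medskip

\noindent{\bf Theorem E. }{\em For a suitable decomposition into flow boxes, a neighborhood in $\DD$ of the holonomy of a hypertaut foliation maps continuously to $\Fl$, by a map which fixes the flat data.}

\medskip

Theorem A follows at once. Theorem B combines it with a compactness argument and with Gabai's branched surfaces.

Several ideas are borrowed. Foliations with vertical holes go back to Thurston \cite{Th1}. Absorbing holonomy by infinite repetition is a familiar device, used for example by Li \cite{Li}. Cutting an isotopy into short pieces with disjoint supports, in order to gain a derivative, is in the spirit of Tsuboi \cite{Ts}. Lemma \ref{sack} is a form of a theorem of Sacksteder \cite{Sa}, and the compactness argument uses the Lipschitz normalization of Deroin, Kleptsyn and Navas \cite{DKN}.

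\section{Foliations, flows, and sections}\label{background}

Throughout, $M$ is a closed, connected, oriented smooth 3-manifold. Fix a smooth flow $\Phi$ without fixed points, and call its orbits {\em vertical}. A foliation is {\em transverse} to $\Phi$ if, in small flow boxes, its plaques are graphs of continuous functions and $\Phi$ crosses them positively. We topologize the set $\Fol(\Phi)$ of such foliations by uniform convergence of these graphs over compact families of plaques. Every foliation is isotopic to one transverse to some $\Phi$ \cite{Ca}, and its Euler class is then that of $TM/T\Phi$. A foliation is {\em taut} if every leaf meets a closed transversal.

A {\em vertical homeomorphism} is a map $p\mapsto\Phi_{f(p)}(p)$, with $f$ continuous, which is strictly increasing along each orbit. Vertical homeomorphisms act on $\Fol(\Phi)$. The admissible functions $f$ form a convex set, so each vertical homeomorphism is canonically isotopic to the identity.

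We use three standard facts. A hypertaut foliation has no compact leaf, and is therefore taut. Hypertautness is an open condition in $\Fol(\Phi)$, because a weak limit of normalized invariant measures is invariant. Finally, an invariant measure of a taut foliation is positive on some closed transversal, so its class in $H^1(M;\RR)$ is nonzero.

\begin{df}
A {\em section} is a compact smooth surface $H\subset M$, possibly with boundary, which is transverse to $\Phi$ and whose interior meets every orbit. Cut $M$ along $\Int H$ and collapse each resulting orbit segment to a point. We always take $\partial H$ in general position, so that the quotient is a branched surface $B(H)$. Let $\Fol(\Phi,H)\subset\Fol(\Phi)$ consist of the foliations for which each component of $H$ lies in a leaf.
\end{df}

\begin{lem}\label{carry}
If $B(H)$ carries no closed surface, then every foliation in $\Fol(\Phi,H)$ is hypertaut.
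\end{lem}

\begin{proof}
Given an invariant measure, assign to each sector the mass of an orbit segment over it, with the lower endpoint included and the upper one excluded. This is a nonzero, nonnegative solution of the branch equations. Their coefficients are integers, so they have such a solution in integers. That solution describes a closed surface carried by $B(H)$.
\end{proof}

For local questions we may assume that the section consists of disks.

\begin{lem}\label{disks}
After a vertical homeomorphism, any $\FF\in\Fol(\Phi)$ lies in $\Fol(\Phi,H)$ for a section $H$ which is a union of disks. For $\FF'$ near $\FF$ there is then a vertical homeomorphism, depending continuously on $\FF'$ and trivial for $\FF'=\FF$, which carries $\FF'$ into $\Fol(\Phi,H)$.
\end{lem}

\begin{proof}
Choose finitely many closed plaques, in distinct leaves, whose interiors meet every orbit. They are graphs, so a vertical homeomorphism carries slightly larger plaques onto nearby smooth graphs. Putting the boundaries in general position gives $H$. For $\FF'$ near $\FF$, the plaque of $\FF'$ through the center of a component of $H$ is the graph of a small function over it. Subtract this function, damped by a fixed cutoff equal to $1$ near that component.
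\end{proof}

\section{Holonomy data}\label{data}

Fix a section $H$, and a simplicial triangulation of $B(H)$ in which the branch locus is a subcomplex. Over each triangle $\sigma$ lies a flow box $\sigma\times[0,1]$, with top and bottom in $H$, which we call a {\em brick}. Its side consists of three {\em columns}, one over each edge. A {\em wall} is a rectangle common to two columns whose bricks lie on opposite sides of it. Each column is either one wall or two walls stacked vertically. The top and bottom edges of every wall lie in $H$.

Choose a horizontal direction on each wall $e$. A set of {\em holonomy data} $x$ assigns to $e$ an increasing homeomorphism $x_e$ from its first vertical edge to its last. Reversing the direction replaces $x_e$ by its inverse. Vertical edges are parameterized by flow time, so the holonomy data form a convex set $\DD$, which we give the uniform topology.

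The flow and the orientation of $M$ orient each $\partial\sigma$, and the two bricks adjacent to a wall traverse it in opposite directions. Choose a vertical edge $T_\sigma$ of each brick, and let $T$ be the abstract disjoint union of these closed intervals. Transport once around $\partial\sigma$, using the maps $x_e^{\pm1}$, is a homeomorphism $r_\sigma(x)$ of $T_\sigma$. Together these form a homeomorphism $r(x)$ of $T$. The set of {\em flat} data is
$$\Fl=\{x\in\DD\mid r(x)=\id\}.$$

Let $\mathcal V$ be the convex set of vertical homeomorphisms whose function $f$ vanishes on $H$ and on all vertical edges.

\begin{prop}\label{product}
There is a continuous map $x\mapsto\FF_x$ from $\Fl$ to $\Fol(\Phi,H)$ such that $\FF_x$ has holonomy $x$. The map $(x,v)\mapsto v(\FF_x)$ is a homeomorphism $\Fl\times\mathcal V\to\Fol(\Phi,H)$.
\end{prop}

\begin{proof}
In fixed coordinates, foliate each wall $e$ by the segments from $t$ to $x_e(t)$. Since $r_\sigma=\id$, the side of each brick is then foliated by circles, the graphs of functions $g_t$ for $t\in T_\sigma\cong[0,1]$. Identify $\sigma$ with the unit disk, and fill the brick with the graphs of $(1-s)t+s\,g_t(\theta)$, where $(s,\theta)$ are polar coordinates. This defines $\FF_x$.

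Conversely, any $\FF\in\Fol(\Phi,H)$ is a product on each brick, so its holonomy $x$ is flat. On each brick, move the leaf of $\FF_x$ through $t\in T_\sigma$ vertically onto the leaf of $\FF$ through $t$. These maps fix the vertical edges and agree on the walls. They give the unique $v\in\mathcal V$ with $v(\FF_x)=\FF$, and $v$ depends continuously on $\FF$.
\end{proof}

\begin{df}\label{move}
Let $x\in\DD$, and let $e$ be a wall between $\sigma$ and $\sigma'$, directed as in $\partial\sigma$, with first vertical edge $T_e$. Let $u:T_e\to T_\sigma$ be transport backward along $\partial\sigma$, and let $u':T_e\to T_{\sigma'}$ be transport forward along $\partial\sigma'$. Each stops on first reaching the chosen edge, so neither involves $x_e$. The {\em move} from $\sigma$ across $e$ is
$$g=u'u^{-1}:u(T_e)\to u'(T_e).$$
A {\em chain} is a finite sequence of points of $T$, together with moves taking each point to the next. Each move must be defined on a neighborhood in $T$ of the point to which it is applied.
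\end{df}

Moves and their domains depend continuously on $x$. Whether a domain contains a given endpoint of $T$ is independent of $x$. For flat data, a move is the holonomy of $\FF_x$ along a path crossing $e$ once, and the two moves across $e$ are mutually inverse.

\begin{lem}\label{chains}
Suppose that $H$ is a union of disks and that $x\in\Fl$. Then every leaf of $\FF_x$ meets $\Int T$, and the holonomy germ of any leafwise path between points of $\Int T$ is realized by a chain in $\Int T$. From each endpoint of $T$ there is a chain ending in $\Int T$.
\end{lem}

\begin{proof}
A leaf meets $H$ in a locally finite family of disjoint closed disks. The complement is nonempty and is covered by interior levels of bricks. A path can be homotoped off the disks and into general position. It then crosses walls only at interior levels, and so gives a chain.

The top of a brick lies in a disk of $H$. Take a generic path in this disk from there to its boundary, and follow the bricks immediately beneath the path. Each move takes a neighborhood of an upper endpoint to a neighborhood of an upper endpoint, until the path crosses $\partial H$. That last move takes the endpoint to an interior point. Lower endpoints are treated in the same way.
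\end{proof}

\section{Perturbations along curves}\label{twists}

We first compute the effect of a twist on a single wall. Keep the notation of Definition \ref{move}, and let $\psi$ be an increasing homeomorphism of $T_\sigma$ supported in the domain of $g$. To {\em twist by $\psi$ along $g$} is to make the replacement
\begin{equation}\label{twist}
x_e\longmapsto x_e\circ u^{-1}\psi^{-1}u .
\end{equation}

\begin{prop}\label{onewall}
This twist replaces $r_\sigma$ by $r_\sigma\psi^{-1}$ and $r_{\sigma'}$ by $(g\psi g^{-1})\,r_{\sigma'}$. The other relations are unchanged.
\end{prop}

\begin{proof}
The map $x_e$ occurs once in $r_\sigma$, where it is preceded by $u^{-1}$. Its inverse occurs once in $r_{\sigma'}$, where it is followed by $u'$. It occurs in no other relation. Substituting (\ref{twist}) gives both formulas.
\end{proof}

Twisting in turn across the walls met by an embedded curve in a leaf, with a thin support, therefore changes only the relations at the two ends of the curve. If the curve is closed and its holonomy $h$ preserves the support, the two changes are $\psi^{-1}$ and $h\psi h^{-1}$. They cancel when $\psi$ commutes with $h$, and this is the twist of \cite{Go,HK}. We need the version for a branching family of rays.

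\begin{df}\label{tree}
A {\em tree} for $x\in\DD$ is a family of pairwise disjoint, nondegenerate compact intervals $J_v\subset T$, indexed by the vertices of a rooted tree, with these properties.
\begin{enumerate}
\item The root $o$ has one child, and every other vertex has one or two.
\item If $w$ is a child of $v$, then $J_w=g_w(J_v)$ for a specified move $g_w$ defined on $J_v$.
\item The moves entering and leaving a given $J_v$ cross distinct walls.
\end{enumerate}
Let $k_v:J_o\to J_v$ be the composite of the moves leading to $v$. If $v$ has two children, travel positively around its brick from the wall by which $J_v$ is entered. Call the child whose wall is met first $v'$, and the other $v''$.

A {\em profile} is a family of increasing homeomorphisms $\psi_v$ of $J_o$ such that $\psi_v=\psi_w$ when $w$ is the only child of $v$, and $\psi_v=\psi_{v'}\psi_{v''}$ when $v$ has two children.
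\end{df}

\begin{prop}\label{treetwist}
Suppose that $r(x)$ is supported in the root intervals of finitely many mutually disjoint trees. On each tree choose a profile with $\psi_o=r(x)|_{J_o}$. For every vertex $v$ and child $w$, twist by $k_v\psi_wk_v^{-1}$ along $g_w$, computing all transports from $x$. On each wall these twists have disjoint supports, and performing them all gives flat data.
\end{prop}

\begin{proof}
Each $J_v$ is invariant under $r(x)$, so transporting it around its brick sweeps out a closed band. Bands of the same brick are disjoint. The twist along $g_w$ takes place on the strip of its wall which is common to the bands of $J_v$ and $J_w$. By (3), the strips used on one wall are disjoint. A product of interval homeomorphisms with disjoint supports is a homeomorphism, so the new data are well defined. They preserve every band, and agree with $x$ outside the bands. It remains to check the relations band by band.

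On a root band, Proposition \ref{onewall} gives the new relation $r(x)\psi_o^{-1}=\id$. On any other band $r(x)$ is the identity, so $k_v$ and transport by $x$ give a single-valued vertical coordinate with values in $J_o$. In this coordinate the new holonomy is $\psi_v$ on the entering wall, $\psi_w^{-1}$ on the wall leading to a child $w$, and the identity elsewhere. The holonomy around the band is thus conjugate to $\psi_w^{-1}\psi_v$ or to $\psi_{v''}^{-1}\psi_{v'}^{-1}\psi_v$. Both are the identity.
\end{proof}

All our profiles come from dividing up the time of one isotopy. Put
$$\varphi_s=(1-s)\id+s\,r(x)|_{J_o},\qquad 0\le s\le1.$$
Give the root the time interval $[0,1]$. An only child inherits the interval of its parent. At a fork, cut the interval in two, allowing one part to be a point, and give the first part to $v'$ and the second to $v''$. If $v$ receives $[a_v,b_v]$, then
\begin{equation}\label{profile}
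\psi_v=\varphi_{a_v}^{-1}\varphi_{b_v}
\end{equation}
is a profile with $\psi_o=r(x)|_{J_o}$.

\section{Abundance}\label{abundance}

In this section we show that a hypertaut foliation has finitely many trees whose roots meet every leaf, and that these trees survive small changes of the data. The starting point is the existence of holonomy. We include a proof, since no smoothness is available.

\begin{lem}\label{sack}
Let $K$ be a minimal set of a hypertaut $\FF\in\Fol(\Phi)$. Then some leaf of $K$ contains a loop whose holonomy moves points of $K$ arbitrarily close to the base point.
\end{lem}

\begin{proof}
Suppose not. An {\em arc} is a compact vertical segment, and a {\em copy} of an arc is its image under the holonomy of a path. Since $K$ is not a compact leaf, each leaf of $K$ meets infinitely often every arc whose interior meets $K$. For such an arc $I$ and any arc $E$, let $N_I(E)$ be the largest number of copies of $I$ in $E$ with disjoint interiors.

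We claim that $N_I(E)$ is finite. Otherwise some copies of $I$ shrink to a point of $K$. A short arc about that point has a copy in $\Int I$. Hence there are holonomy maps $h:I\to\Int I$ with arbitrarily short image. One of them moves a point $b\in K\cap I$. The points $h^k(b)$ then converge to a fixed point of $h$ in $K$, and the corresponding loop contradicts our assumption.

The function $N_I$ takes the same value on all copies of an arc. It vanishes on arcs which miss $K$, and it is additive on adjacent arcs up to an error of at most $1$. Fix an arc $E_0$ whose interior meets $K$. Any arc $E$ can be cut into finitely many arcs, each of which misses $K$ or has a copy in $E_0$. Thus $N_I(E)\le c_E(N_I(E_0)+1)$, with $c_E$ independent of $I$.

Let $I_n$ shrink to a point of $K$. Then $N_{I_n}(E_0)\to\infty$. Along a nonprincipal ultrafilter, set
$$\mu(E)=\lim N_{I_n}(E)/N_{I_n}(E_0).$$
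This function is finite, additive and holonomy invariant, and $\mu(E_0)=1$. A short arc about a point of $K$ has many disjoint copies in $E_0$, so its value is small. Therefore $\mu$ defines a non-atomic invariant transverse measure, a contradiction.
\end{proof}

Our trees are generated by the following finite objects.

\begin{df}
A {\em trap} for $x\in\DD$ is a finite family of disjoint compact intervals in $\Int T$. Each interval $I$ has one or two specified moves, its {\em exits}, which are defined near $I$ and map $I$ into the interior of an interval of the family. One interval with a single exit contains a specified nondegenerate compact interval $J$, the {\em inlet}. We require that
\begin{enumerate}
\item the images of the intervals under their exits are pairwise disjoint, and are disjoint from $J$;
\item from any interval, the exits lead eventually to an interval with two exits.
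\end{enumerate}
\end{df}

These conditions are open in $x$. Applying to $J$ all possible sequences of exits gives intervals $J_v$ indexed by a rooted tree. They are pairwise disjoint. Indeed, if two of them meet, then by (1) either both are $J$ or they were produced by the same last exit, and one may go back a step.

If $x$ is flat, condition (3) of Definition \ref{tree} follows, since crossing a wall twice would repeat an interval. That condition involves only the list of exits. Hence a trap for $x\in\Fl$ generates a tree for all data near $x$, always with the same index set and the same root $J_o=J$. By (2), the distance between successive forks is bounded.

\begin{prop}\label{traps}
Suppose that $H$ is a union of disks, that $x\in\Fl$, and that $\FF_x$ is hypertaut. Then there are finitely many mutually disjoint traps for $x$ such that every leaf meets the interior of an inlet.
\end{prop}

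\begin{proof}
Fix a minimal set $K$. We also write $K$ for its preimage in $T$.

\medskip
\noindent{\bf Step 1.} {\em An embedded closed curve.} By Lemmas \ref{chains} and \ref{sack}, there is a closed chain $p_0,\dots,p_m=p_0$ in $K\cap\Int T$ whose holonomy $h$ moves points of $K$ arbitrarily near $p_0$. Take $m$ minimal. Then $p_0,\dots,p_{m-1}$ are distinct, for otherwise $h$ would be a product of conjugates of the holonomies of two shorter closed chains.

Choose $b\in K$ very near $p_0$ with $h(b)\ne b$. Reversing the chain if necessary, assume that $h$ moves $b$ toward $p_0$. The points $h^k(b)$ converge to a fixed point in $K$, and we replace the chain by the nearby closed chain through that point. Its points, again denoted $p_j$, are still distinct.

Let $A_0$ be the open interval between $p_0$ and $h^k(b)$. Take $k$ so large that its successive images $A_0,\dots,A_{m-1}$ along the chain have disjoint closures, and let $A$ be their union. Then $A$ meets $K$. If we apply the moves of the chain cyclically, a point of $A$ stays in $A$, never repeats, and spirals onto $\{p_0,\dots,p_{m-1}\}$.

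\medskip
\noindent{\bf Step 2.} {\em A return path.} The leaf of $p_0$ is dense in $K$, so some chain in $\Int T$ runs from $\{p_0,\dots,p_{m-1}\}$ to $A$. Take a shortest one, and renumber cyclically so that it starts at $p_0$. Let $q\in A$ be its last point and $\delta$ its holonomy. Its intermediate points are distinct and lie outside $A\cup\{p_0,\dots,p_{m-1}\}$.

\medskip
\noindent{\bf Step 3.} {\em The trap.} Let $U_0\subset A$ be a compact interval about $q$, so short that its successive images $U_0,U_1,U_2,\dots$ along the spiral are disjoint. The set
$$Z=\{p_0,\dots,p_{m-1}\}\cup\textstyle\bigcup_kU_k$$
is compact and misses the intermediate points of the return path. So $p_0$ has a neighborhood $N$ whose intermediate images along that path are disjoint from one another and from $Z$, and which satisfies $\delta(N)\subset\Int U_0$. Choose $0<k_1<k_2$ with $U_{k_1},U_{k_2}\subset N$.

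The intervals of the trap are $U_0,\dots,U_{k_2}$, together with the intermediate images of $U_{k_1}$ and $U_{k_2}$ along the return path. The exits are the moves $U_k\to U_{k+1}$ for $k<k_2$, and the moves along the two copies of the return path. Thus $U_{k_1}$ has two exits, and it can be reached from every interval. The intervals $\delta(U_{k_1})$ and $\delta(U_{k_2})$ are disjoint and miss $q=\delta(p_0)$. Take for $J$ a short interval about $q$ which misses both. Finally, enlarge the intervals other than $U_0$ slightly, one after another, so that every exit maps into an interior. This is a trap, and $\Int J$ meets $K$.

\medskip
\noindent{\bf Step 4.} {\em All minimal sets.} Every leaf which meets $A$ accumulates on $K$. These leaves form an open set which contains $K$ and meets no other minimal set. As $K$ varies, these open sets cover $M$, because the closure of every leaf contains a minimal set. Hence there are finitely many minimal sets.

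Each interval in Step 3 meets $K$ and can be made as short as we like. So the traps of distinct minimal sets can be made disjoint. Every leaf accumulates on some minimal set, and therefore meets the interior of the corresponding inlet.
\end{proof}

\section{The local structure}\label{local}

In this section $H$ is a union of disks, $x\in\Fl$, and $\FF_x$ is hypertaut. Fix traps as in Proposition \ref{traps}, and let $O$ be the union of the interiors of their inlets.

We first use finitely many twists to sweep a small failure of flatness into $O$. For later use, call $y\in\DD$ {\em smooth} if each $y_e$ is a $C^\infty$ diffeomorphism with derivative $1$ near both endpoints. Smooth data are dense in $\DD$. Their column holonomies and moves are smooth, and $r(y)$ is the identity near $\partial T$.

\begin{lem}\label{sweep}
There are a neighborhood $\mathcal U$ of $x$ in $\DD$ and a continuous map $P:\mathcal U\to\DD$, equal to the identity on $\mathcal U\cap\Fl$, such that each $r(P(y))$ has compact support in $O$. Moreover, $x$ is a limit of smooth data $z$ for which $r(z)$ has compact support in $O$.
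\end{lem}

\begin{proof}
Consider finite lists of relatively open intervals $V_1,\dots,V_n\subset T$ and moves $g_1,\dots,g_n$ such that $g_i$ is defined on a neighborhood of $\overline V_i$ and
$$g_i(\overline V_i)\subset O_{i-1},\qquad\text{where } O_i=O\cup V_1\cup\dots\cup V_i.$$
By Lemma \ref{chains}, every point of $T$ starts a chain ending in $O$. Working backward along that chain gives a list for which $O_n$ contains the point. Lists can be concatenated, so by compactness there is a list with $O_n=T$. Its properties persist for data near $x$.

Suppose that $y$ is near $x$ and that $r=r(y)$ is supported in a fixed compact set $C_i\subset O_i$. This holds for $i=n$ with $C_n=T$. We describe one twist which achieves the same with $i-1$ in place of $i$.

Choose a compact interval $E\subset V_i$ whose relative interior contains $C_i\setminus O_{i-1}$. Each endpoint of $E$ not in $\partial T$ has a closed neighborhood in $V_i$ which either lies in $O_{i-1}$ or misses $C_i$. Attach to $E$ a short collar in the interior of that neighborhood. Let $\psi$ equal $r$ on $E$, be affine on the collars, and be the identity elsewhere. For $r$ near the identity, $\psi$ is a homeomorphism supported in $V_i$. It depends continuously on $r$, and is trivial if $r$ is.

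Now $r\psi^{-1}$ is the identity on $r(E)$, and $\psi$ is the identity on any collar whose neighborhood misses $C_i$. Hence $r\psi^{-1}$ is supported in a fixed compact subset of $O_{i-1}$. So is $g_i\psi g_i^{-1}$. By Proposition \ref{onewall}, twisting by $\psi$ along $g_i$ has the required effect. The composite of these twists for $i=n,\dots,1$ is $P$.

If $y$ is smooth, use a smooth monotone interpolation on those collars where the affine one is not the identity. Then $\psi$ is smooth and is the identity near the ends of the domain of $g_i$, so the data remain smooth. Each $\psi$ tends uniformly to the identity as $y\to x$. This proves the last assertion.
\end{proof}

\begin{thm}\label{retract}
There are a neighborhood $\mathcal U$ of $x$ in $\DD$ and a continuous map $\Pi:\mathcal U\to\Fl$ which is the identity on $\mathcal U\cap\Fl$.
\end{thm}

\begin{proof}
For $y$ near $x$, put $z=P(y)$. The traps generate disjoint trees for $z$, and $r(z)$ is supported in their roots. Let $\Pi(y)$ be the flat data given by Proposition \ref{treetwist}, with profiles of the form (\ref{profile}). If $y$ is flat then every twist is trivial, and $\Pi(y)=y$. It remains to divide the time at the forks so that $\Pi$ is continuous.

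Let $d(v)$ be the number of forks among the proper ancestors of $v$, and set
$$W(v)=\sum_{w}\left(\tfrac34\right)^{d(w)-d(v)}|J_w|,$$
where $w$ runs over $v$ and its descendants. The lengths $|J_w|$ sum to at most $|T|$, and only finitely many vertices have a given value of $d$. So the series converges uniformly in $z$, and $W(v)$ is a positive continuous function of $z$. We have $W(o)\le|T|$, and $W(w)\le W(v)$ if $w$ is the only child of $v$. At a fork,
$$W(v)\ge\tfrac34\big(W(v')+W(v'')\big).$$

Fix a continuous $\beta:[0,1]\to[0,1]$ equal to $1$ on $[0,\frac25]$ and to $0$ on $[\frac35,1]$. At a fork $v$, give $v'$ the fraction
\begin{equation}\label{greedy}
\beta\left(\frac{W(v')}{W(v')+W(v'')}\right)
\end{equation}
of the time interval, and give $v''$ the rest. A child $w$ which receives a positive fraction satisfies
$$W(w)\le\tfrac35\big(W(v')+W(v'')\big)\le\tfrac45W(v).$$
By induction, every vertex $w$ with $a_w<b_w$ satisfies
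\begin{equation}\label{decay}
|J_w|\le W(w)\le\left(\tfrac45\right)^{d(w)}|T|.
\end{equation}
For all other vertices, $\psi_w=\id$.

Each individual twist depends continuously on $z$. The twist along $g_w$ is supported in the strip obtained by transporting $J_w$ part of the way around its brick. Along a convergent sequence of data, these finitely many transport maps are equicontinuous. By (\ref{decay}), the twists with $d(w)>n$ are then supported in disjoint strips whose widths tend to zero with $n$, uniformly along the sequence. Hence $\Pi$ is continuous.
\end{proof}

\noindent{\em Proof of Theorem A.} Let $\FF$ be hypertaut. By Lemma \ref{disks}, we may assume that $\FF\in\Fol(\Phi,H)$ with $H$ a union of disks, and that a neighborhood of $\FF$ deforms into $\Fol(\Phi,H)$ keeping $\FF$ fixed. By Proposition \ref{product}, write $\FF=(x,v)\in\Fl\times\mathcal V$. The formula
$$(y,v_1,s)\longmapsto\big(\Pi((1-s)y+sx),\ (1-s)v_1+sv\big)$$
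contracts a neighborhood of $(x,v)$ to that point and keeps it fixed. The combined homotopy fixes $\FF$, so it contracts a sufficiently small neighborhood within any prescribed one. \qed

\section{The main result}\label{main}

To pass from local contractibility to finiteness we need compactness. Here $H$ may be any section.

\begin{prop}\label{compact}
There is a compact set $\mathcal K\subset\Fol(\Phi,H)$ such that every foliation in $\Fol(\Phi,H)$ is carried into $\mathcal K$ by a vertical homeomorphism.
\end{prop}

\begin{proof}
Let $Y\subset M$ be the union of the vertical edges of the bricks, and let $\nu$ be the measure on $Y$ given by flow time. Let $n$ be the number of walls. For $x\in\Fl$, regard the $x_e^{\pm1}$ as partial homeomorphisms of $Y$, and put
$$\nu_x=\sum_\gamma(4n)^{-|\gamma|}\,\gamma^*\nu .$$
The sum is over all words $\gamma$ in these maps, including the empty word, and $\gamma^*\nu$ is zero off the domain of $\gamma$. The measure $\nu_x$ has no atoms, dominates $\nu$, and has mass at most $2\nu(Y)$. Each $x_e^{\pm1}$ expands it by a factor of at most $4n$.

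The section $H$ cuts $Y$ into finitely many segments. Reparameterize each segment so that $\nu_x$ becomes a constant multiple of $\nu$ on it. The multiples lie between $1$ and a constant independent of $x$. The reparameterization extends to a vertical homeomorphism fixing $H$, by interpolating along walls and coning over bricks. Afterward every $x_e$ is $L$-bi-Lipschitz, with $L$ independent of $x$.

The flat $L$-bi-Lipschitz data form a compact set, by the Arzel\`a--Ascoli theorem. By Proposition \ref{product}, its image under $x\mapsto\FF_x$ is the required set $\mathcal K$.
\end{proof}

\begin{cor}\label{fixedB}
If $B(H)$ carries no closed surface, then the foliations in $\Fol(\Phi,H)$ are taut and fall into finitely many deformation classes.
\end{cor}

\begin{proof}
They are hypertaut by Lemma \ref{carry}. By Theorem A and the openness of hypertautness, each point of $\mathcal K$ has a neighborhood contained in one deformation class. Finitely many such neighborhoods cover $\mathcal K$.
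\end{proof}

The remaining ingredient is the following. The first assertion is from \cite[Section 6]{Ga2} and the second is from \cite{GO}.

\begin{thm}[Gabai; Gabai--Oertel]\label{gabai}
A closed orientable atoroidal 3-manifold contains finitely many essential branched surfaces $B_1,\dots,B_N$ such that every nowhere dense essential lamination, after splitting finitely many leaves and an isotopy, is fully carried by some $B_i$. An essential branched surface carries no sphere and no compressible torus.
\end{thm}

\noindent{\em Proof of Theorem B.} Let $\FF$ be a taut foliation of the hyperbolic manifold $M$, with non-extremal Euler class. We first recall the standard passage from $\FF$ to a branched surface.

Along a transverse flow, blow up a countable family of leaves with dense union, and fill the resulting product regions with parallel leaves. The new foliation $\FF'$ is deformation equivalent to $\FF$. Indeed, the collapsing map moves points along the flow by a continuous function $f$. For $s<1$ the function $sf$ defines a vertical homeomorphism, and the images of $\FF'$ converge to $\FF$ as $s\to1$.

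Removing the interiors of the product regions leaves a nowhere dense essential lamination. By Theorem \ref{gabai}, after further blow-ups and an isotopy, it is fully carried by some $B_i$ and contains the horizontal boundary of the fibered neighborhood $N(B_i)$. The closure $G$ of $M\setminus N(B_i)$ is cut out of the product regions by the vertical boundary annuli of $N(B_i)$. Since $B_i$ is essential, these annuli are isotopic to unions of fibers of the product regions. Thus $G\cong S\times[0,1]$ for a compact surface $S$. An isotopy supported in the product regions makes $\FF'$ horizontal on $G$ and transverse to the fibers of $N(B_i)$. The product structure on $G$ is unique up to isotopy \cite{Wa}, so it may be fixed in advance for each $i$.

Let $\Phi$ be a flow along the fibers of $N(B_i)$ and of $G$, directed by the co-orientation, and put $H=S\times\{1\}$. Then $H$ is a section, $B(H)=B_i$, and $\FF'\in\Fol(\Phi,H)$. At most $2N$ pairs $(\Phi,H)$ arise in this way.

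Suppose that $B_i$ carries a closed connected surface $\Sigma$. Then $\Sigma$ is transverse to $\Phi$, so $\langle e(\FF),[\Sigma]\rangle=\chi(\Sigma)$. Since $e(\FF)$ is non-extremal, $\Sigma$ is a sphere or a torus. By Theorem \ref{gabai} it is an incompressible torus, which is impossible in a hyperbolic manifold. So Corollary \ref{fixedB} applies to each of the finitely many pairs $(\Phi,H)$ that arise. \qed

\section{Adding a derivative}\label{smooth}

We return to the setting of Section \ref{local}, and divide the time at the forks differently.

\begin{prop}\label{holder}
The point $x$ is a limit of flat data whose wall maps are $C^{1+\alpha}$ diffeomorphisms with derivative $1$ near the endpoints. Here $\alpha>0$ may depend on the approximation.
\end{prop}

\begin{proof}
By Lemma \ref{sweep}, choose smooth data $z$ near $x$ such that $r(z)$ has compact support in $O$. Let $z^\infty$ be the flat data obtained from $z$ by Proposition \ref{treetwist} with the rule (\ref{greedy}). The proof of Theorem \ref{retract} shows that $z^\infty\to x$ as $z\to x$.

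Fix $z$. Define flat data $z^n$ by using (\ref{greedy}) at the forks with $d(v)<n$, and halving the time interval at all other forks. The data $z^n$ and $z^\infty$ differ only on the strips with $d(w)>n$. The $J_w$ are disjoint, so their lengths tend to zero, and therefore $z^n\to z^\infty$. It suffices to show that each $z^n$ has the stated regularity. Constants $C$ below may depend on $z$ and $n$.

Since $b_w-a_w\le2^{n-d(w)}$ and the isotopy $\varphi_s$ is smooth,
\begin{equation}\label{small}
\|\psi_w^{-1}-\id\|_{C^2}\le C\,2^{-d(w)} .
\end{equation}
Also, $\psi_w$ is the identity near $\partial J_o$.

The logarithms of the derivatives of the moves are Lipschitz, and the intervals along a branch of the tree are disjoint. By the chain rule, the oscillation of $\log Dk_v$ on $J_o$ is at most $C|T|$. It follows that $Dk_v\le C|J_v|$. A second use of the chain rule bounds the Lipschitz constant of $\log Dk_v$ by $C$ times the sum of $\sup Dk_{v_1}$ over the proper ancestors $v_1$ of $v$. This is again at most $C|T|$.

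Let $w$ be a child of $v$. By (\ref{twist}), the twist along $g_w$ composes the wall map with
$$m_w=\ell_w\psi_w^{-1}\ell_w^{-1},\qquad\ell_w=u^{-1}k_v .$$
The functions $\log D\ell_w$ are uniformly Lipschitz, and
$$(\log Dm_w)\circ\ell_w=(\log D\ell_w)\circ\psi_w^{-1}-\log D\ell_w+\log D(\psi_w^{-1}).$$
By (\ref{small}), the right side is bounded by $C2^{-d(w)}$ and is $C$-Lipschitz. The distance between forks is bounded, so $\ell_w$ is a composite of at most $C(d(w)+1)$ maps from a finite list. Hence $D\ell_w\ge C^{-1}\Lambda^{-d(w)}$ for some $\Lambda>1$.

Thus $\log Dm_w$ is bounded by $C2^{-d(w)}$ and has Lipschitz constant at most $C\Lambda^{d(w)}$. Its $\alpha$-H\"older norm is therefore at most
$$C\big(2^{\alpha-1}\Lambda^{\alpha}\big)^{d(w)}.$$
Choose $\alpha>0$ with $2^{\alpha-1}\Lambda^\alpha<1$.

Consider the twists across one wall in one direction. Their supports are disjoint, so the sum of the functions $\log Dm_w$ with $d(w)=d$ obeys the same bound, up to a factor of $2$. These sums form a series in $d$ which converges in the H\"older norm. Hence the product of the $m_w$ is a $C^{1+\alpha}$ diffeomorphism. The twists in the opposite direction contribute another such diffeomorphism at the other edge of the wall. All supports stay away from the ends of the wall, because exits are defined on neighborhoods of the trap intervals.
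\end{proof}

\noindent{\em Proof of Theorem C.} By Lemma \ref{disks} and Proposition \ref{product}, we may apply a vertical homeomorphism and assume that $\FF=\FF_x$, with $H$ a union of disks. Let $x_k\to x$ be given by Proposition \ref{holder}, and put $\FF_k=\FF_{x_k}$. For large $k$, the foliation $\FF_k$ is hypertaut, and it is deformation equivalent to $\FF$ by Theorem A.

The moves of $x_k$ are $C^{1+\alpha_k}$. By Lemma \ref{chains}, so is the whole holonomy pseudogroup of $\FF_k$ on $\Int T$. Form charts on $M$ by pairing smooth coordinates on the local orbit space of $\Phi$ with a local projection along the leaves to $\Int T$. The coordinate changes are products of a smooth map and a holonomy map. So these charts define a $C^{1+\alpha_k}$ structure in which $\FF_k$ is a $C^{1+\alpha_k}$ foliation.

A homeomorphism between differentiable 3-manifolds can be uniformly approximated by diffeomorphisms \cite{Mu}. Apply this to the identity map from the new structure to the original one, and then approximate in the $C^1$ topology by a map of class $C^{1+\alpha_k}$. The result is a $C^{1+\alpha_k}$ diffeomorphism. As a homeomorphism of $M$ it is close to the identity, and so is joined to the identity by a small isotopy. This proves the first assertion.

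For the second, let $\FF$ be taut. If $\FF$ is hypertaut, we are done. Otherwise $b_1(M)>0$, so by hypothesis $M$ is hyperbolic. Gabai \cite[Theorem 5.5]{Ga1} constructs a taut foliation containing a given norm-minimizing surface, which is $C^\infty$ except possibly along torus components of that surface. In a hyperbolic manifold there are no such components. \qed

\medskip

\noindent{\em Proof of Corollary D.} Let $M$ be the circle bundle associated to $\rho$, and let $\Phi$ rotate its fibers. Holonomy on a fixed fiber is a continuous map
$$\Fol(\Phi)\to\Hom(\pi_1\Sigma,\Homeo_+(S^1)),$$
and suspension gives a continuous section near $\rho$. Invariant transverse measures correspond to invariant measures on the circle, so the suspension of $\rho$ is hypertaut. Composing the section, the contraction of Theorem A, and the holonomy map proves local contractibility.

The holonomy action of each $\FF_k$ above preserves a $C^{1+\alpha_k}$ structure on the fiber. A homeomorphism arbitrarily near the identity carries that structure to the standard one. Conjugating by it gives $C^1$ actions converging to $\rho$. \qed

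\section{Epilogue}

Theorem B says nothing about extremal Euler classes, such as those of fibrations. The restriction enters through Proposition \ref{traps}. An inlet has infinitely many disjoint copies, so it is null for every invariant measure. Traps therefore cannot reach the leaves which carry such a measure. We expect this to be a limitation of the method only.

\medskip

\noindent{\bf Conjecture 1.} If $M$ is hyperbolic, then $\Fol(\Phi)$ is locally path connected at every taut foliation.

\medskip

Proposition \ref{compact} and Theorem \ref{gabai} make no assumption on the Euler class. So Conjecture 1 would give finitely many deformation classes of taut foliations on every closed oriented hyperbolic 3-manifold.

The exponent in Theorem C measures the rate at which the trees branch against the rate at which their intervals shrink. We have no control of the second rate, and it is natural to look for better trees.

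\medskip

\noindent{\bf Conjecture 2.} There is a single $\alpha>0$ for which Theorem C holds, with $\alpha_k=\alpha$, for all hypertaut foliations of all closed oriented 3-manifolds.

\end{document}
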